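# The Griffiths group of every abelian threefold in characteristic zero has infinite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nori and Bardelli proved in 1989 that the Griffiths group of a very general complex abelian threefold has infinite rank. We prove this for every abelian threefold over every algebraically closed field of characteristic zero, including $\overline{\mathbb Q}$. We also show that the indecomposable part of $CH^2(A,1)$ has infinite rank for every abelian surface $A$ over such a field. The proof uses the inhomogeneous Picard–Fuchs equation for the transcendental part of the $p$-adic regulator along a Serre–Tate disc.

## 1. Introduction

Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic zero. The Griffiths group $\mathrm{Griff}^i(X)$ consists of the homologically trivial cycles of codimension $i$ modulo algebraic equivalence. We write $CH^2(X,1)_{\rm ind}$ for the cokernel of $\mathrm{Pic}(X)\otimes k^\times\to CH^2(X,1)$.

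**Theorem A.** *For every abelian threefold $A$ over $k$, the space $\mathrm{Griff}^2(A)\otimes\mathbb Q$ is infinite-dimensional. An infinite-dimensional subspace is spanned by Ceresa cycles of smooth plane quartics $C$, pulled back by isogenies $A\to \mathrm{Jac}(C)$.*

**Theorem B.** *For every abelian surface $A$ over $k$, the space $CH^2(A,1)_{\rm ind}\otimes\mathbb Q$ is infinite-dimensional.*

**Corollary C.** *Let $Y$ be a smooth projective variety over $k$.*

1. *If $Y$ has a surjective morphism to an abelian threefold, then $\mathrm{Griff}^i(Y)$ has infinite rank for $2\le i\le\dim Y-1$.*
2. *If $Y$ is a threefold with $h^{3,0}\neq0$ that is rationally dominated by an abelian threefold, then $\mathrm{Griff}^2(Y)$ has infinite rank.*
3. *If $Y$ is a Kummer surface, or a complex K3 surface of Picard rank at least $19$, then $CH^2(Y,1)_{\rm ind}$ has infinite rank.*

### Previous results

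Ceresa [Ce] showed that $C-[-1]_*C$ is not algebraically trivial in the Jacobian of a very general curve of genus at least three. Nori [No] and Bardelli [Ba] proved Theorem A for very general $A$.

Over $\overline{\mathbb Q}$, the known results concern special threefolds.

- Harris [Hr] and Bloch [Bl] found a nontrivial class on the Jacobian of the Fermat quartic. Further nontrivial classes appear in [Ze] and [BST].
- Schoen [Sc] obtained infinite rank using complex multiplication cycles. His method applies to the cube of the Fermat cubic.
- Most recently, [X1, §13], building on [X2], obtains infinite rank for the cubes of certain elliptic curves. It uses semistable reduction and Ceresa cycles along a $2$-power isogeny class.

Gao and Zhang [GZ] prove a Northcott property for Ceresa cycles on an open subset of the moduli space, but this concerns rational equivalence. To my knowledge, it was open even whether $\mathrm{Griff}^2(A)\otimes\mathbb Q\ne0$ for every abelian threefold over $\overline{\mathbb Q}$, or for every product of three elliptic curves. We do not treat the related question modulo a prime, studied in [To] and [Sv].

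Theorem B was known for very general abelian surfaces [Co]. It was also known for squares of elliptic curves defined over $\mathbb Q$, as a consequence of Mildenhall's theorem [Mi]. Del Angel and Müller-Stach [dAMS] found an indecomposable class on all but countably many members of a pencil of K3 surfaces of Picard rank at least $19$. Corollary C gives infinite rank on every K3 surface in that pencil.

### Method

The key idea is that of [dAMS]. Pair the regulator of a family of cycles with the holomorphic form of top degree, obtaining a function $f$, and apply the Picard–Fuchs operator. The result $g$ is algebraic, and it detects the cycles. Over $\mathbb C$ this argument leaves countably many exceptional fibres, which could include all those defined over $\overline{\mathbb Q}$.

We use the equation $p$-adically. There is an open unit disc $|z-1|<1$ of deformations of $A$ whose fibres at all $p$-power roots of unity $\zeta$ are isogenous to $A$. On this disc the equation is
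$$\Big(z\frac d{dz}\Big)^2f=g,$$
and the algebraic origin of $g$ makes it *bounded*. If the Griffiths group had finite rank, all the values $f(\zeta)$ would lie in one finite extension of $\mathbb Q_p$. We show that this forces $g$ to be constant. A complex-analytic argument shows that, after a suitable isogeny, $g$ is not constant.

Several other ideas are borrowed. The use of isogenous Jacobians is Nori's. Expressing $p$-adic Abel–Jacobi values as iterated primitives in Serre–Tate coordinates, and studying them through measures, comes from work on Heegner cycles [BDP], [Bu]. The comparison of complex and $p$-adic solutions of one algebraic differential equation follows [LV]. The choice of $p$ uses an argument of Serre and Ogus and an embedding trick of Cassels.

## 2. The cycles and their differential equation

We prove both theorems together. Fix $d\in\{2,3\}$. For $X$ smooth projective of dimension $d$ over $k$, put
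$$\mathsf G(X)=\begin{cases}\mathrm{Griff}^2(X)\otimes\mathbb Q&\text{if }d=3,\\ CH^2(X,1)_{\rm ind}\otimes\mathbb Q&\text{if }d=2.\end{cases}$$
Correspondences of degree zero act on these groups, and pullback by an isogeny is injective. For an algebraically closed extension $k'/k$, the map $\mathsf G(X)\to\mathsf G(X_{k'})$ is injective: spread a relation out over a smooth $k$-variety and restrict it to a $k$-point.

### 2.1. The families

Let $C$ be a curve of genus $d$, with Jacobian $J$ and polarization class $\lambda$.

*For $d=3$*, let $C_+\subset J$ be an Abel–Jacobi image of $C$. Choose $a\notin C_++C_+$ and put $C_-=a-C_+$. These curves are disjoint, and $Z=C_+-C_-$ is algebraically equivalent to the Ceresa cycle.

*For $d=2$*, choose distinct Weierstrass points $w_\pm$ and a function $h$ with divisor $2w_+-2w_-$. Let $C_\pm$ be the image of $t\mapsto t-w_\pm$. These curves are stable under $[-1]$ and meet transversally at $0$ and $w_+-w_-$. Collino's cycle is $Z=(C_+,h)+(C_-,h)\in CH^2(J,1)$.

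Make this construction for the generic curve of genus $d$, over a finite extension of the function field of $\mathcal M_{d,\mathbb Q}$, and spread out. We obtain an integral affine scheme $S$, smooth over $\mathbb Z[1/2]$, a principally polarized abelian scheme $\mathcal J\to S$, smooth relative curves $\mathcal C_\pm\subset\mathcal J$, and cycles $Z_y$ on the fibres $\mathcal J_y$. The Torelli map is dominant and generically finite. After shrinking $S$ we may therefore assume:

- **(S1)** The map from $S$ to the moduli stack $\mathcal A_d$ is étale. If $d=3$, all the curves are non-hyperelliptic.
- **(S2)** The open set $\mathcal U=\mathcal J\setminus(\mathcal C_+\cup\mathcal C_-)$ is the complement of a relative strict normal crossings divisor in a smooth projective $S$-scheme.

In (S2) one takes $\mathcal J$ itself if $d=2$, and its blow-up along the two curves if $d=3$.

### 2.2. The equation

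For a fibre $U\subset J$, in Betti, de Rham or $p$-adic étale cohomology, put
$$V=H^d(J)/\lambda H^{d-2}(J),\qquad E=\begin{cases}H^3(U)/\lambda H^1(J)&\text{if }d=3,\\ H^2(U)^{[-1]^*=1}&\text{if }d=2.\end{cases}$$
The localization sequence gives an extension
$$0\to V\to E\to\mathbb Q(-2)\to0. \tag{2.1}$$
For $d=3$ the quotient is generated by $C_+-C_-$. For $d=2$ it is generated by the loop in the dual graph of $C_+\cup C_-$, because $[-1]$ acts by $-1$ on $H_1(C_\pm)$ and on $H^3(J)$. In both cases the class of $Z$ with supports is a generator. Hence (2.1), twisted by $2$, represents up to a nonzero rational factor the image in $\mathrm{Ext}^1(\mathbb Q,V(2))$ of the Abel–Jacobi class, or regulator, of $Z$ [Ja, §9].

Let $0\to\mathcal V\to\mathcal E\to\mathcal O\to0$ be the de Rham version of (2.1) on $S_{\mathbb Q}$, with Gauss–Manin connection $\nabla$ and Hodge filtration $F^\bullet$. Since $S$ is affine, we can fix an algebraic section $e$ of $F^2\mathcal E$ lifting $1$. By Griffiths transversality,
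$$\eta:=\nabla e\in\Gamma(S_{\mathbb Q},F^1\mathcal V\otimes\Omega^1).$$
We study formal, holomorphic and $p$-adic analytic sections $\nu$ of $\mathcal V$ satisfying
$$\nabla\nu=\eta. \tag{2.2}$$
These are exactly the sections $e-e'$, where $e'$ is a horizontal lift of $1$.

Write $H_y=H^1_{\rm dR}(\mathcal J_y)$ and $F_y=F^1H_y$. We identify $\mathcal V_y$ with the primitive part of $\wedge^dH_y$. It is an irreducible representation of $\mathrm{Sp}(H_y)$, and $F^d\mathcal V_y=\wedge^dF_y$ is a highest weight line. The symplectic form induces a horizontal perfect pairing $\langle\ ,\ \rangle$ on $\mathcal V$, with $(F^j)^\perp=F^{d+1-j}$. In particular,
$$\langle\eta,F^d\mathcal V\rangle=0. \tag{2.3}$$

By (S1), the Kodaira–Spencer map identifies the tangent space of $S_{\mathbb Q}$ with the part of $\mathfrak{sp}(H_y)$ of Hodge degree $-1$. Irreducibility then gives:

- **(K1)** $F^{d-1}\mathcal V$ is spanned by sections of $F^d\mathcal V$ and their first derivatives.
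- **(K2)** For $j\ge1$, the $\mathcal O$-linear map $\mathrm{gr}^j_F\mathcal V\to\mathrm{gr}^{j-1}_F\mathcal V\otimes\Omega^1$ induced by $\nabla$ is injective on every fibre.

The only nontriviality result that we quote is the following.

**Fact 1.** *On each component of $S(\mathbb C)$, the extension of local systems (2.1) does not split.*

For $d=3$, translating a curve changes its Abel–Jacobi class only in the part coming from $\lambda H^1$. So the extension comes from $\mathcal M_3$, where its class restricts on the Torelli group to twice the Johnson homomorphism [Ha, §6]. For $d=2$, nonvanishing follows from Colombo's monodromy computation [Cb]; see [LW, §1]. These rational classes remain nonzero on each component of $S(\mathbb C)$, because its fundamental group has image of finite index in the mapping class group.

The next lemma expresses the nonvanishing of Griffiths' infinitesimal invariant, computed for these cycles in [CP] and [Co].

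**Lemma 2.1.** *Equation (2.2) has no holomorphic solution with values in $F^2\mathcal V$ on any nonempty open subset of $S(\mathbb C)$.*

*Proof.* Let $v$ be such a solution on a connected open set. The map in (K2) sends the class of $v$ in $\mathrm{gr}^2_F\mathcal V$ to the class of $\eta$. This map has an algebraic left inverse, since $S$ is affine. Thus $v$ agrees modulo $F^3$ with an algebraic section of $F^2\mathcal V$. If $d=3$, subtract that section and repeat the argument with $j=3$. Hence $v$ is algebraic. Then $e-v$ is a horizontal lift of $1$ on a whole component, contrary to Fact 1. ∎

### 2.3. Isogeny translates

For an abelian variety $A$ of dimension $d$ over $k$, let $\mathsf C(A)\subset\mathsf G(A)$ be the span of the classes $\psi^*Z_y$, where $y\in S(k)$ and $\psi:A\to\mathcal J_y$ is an isogeny.

**Lemma 2.2.** *Let $k'/k$ be an algebraically closed extension. If $y\in S(k')$ and $\psi:A_{k'}\to\mathcal J_y$ is an isogeny, then $y$ and $\psi$ are defined over $k$. Consequently $\mathsf C(A)\to\mathsf C(A_{k'})$ is bijective.*

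*Proof.* The finite group $\ker\psi$ is defined over $k$, so $\mathcal J_y$ descends to $k$. Homomorphisms between abelian varieties do not change under extension of an algebraically closed field, so the polarization descends too. By (S1), $S$ is quasi-finite over the coarse moduli space. Hence $y\in S(k)$, and then $\psi$ descends. ∎

## 3. A sextic form and its nonvanishing

Let $x$ be a point of $S$ with values in a field $\kappa$ of characteristic zero. For $u\in H_x$, define $N_u\in\mathfrak{sp}(H_x)$ by
$$N_u(v)=\langle v,u\rangle u.$$
This operator has square zero and rank at most one. Its action on $\wedge^dH_x$ as a derivation therefore also has square zero.

Trivialize our bundles on the formal neighbourhood of $x$ in $S_\kappa$ by horizontal sections. By (S1), the period map identifies this neighbourhood with the formal neighbourhood of $F_x$ in the Lagrangian Grassmannian of $H_x$. Choose a formal solution $\nu$ of (2.2) and a generator $\omega$ of $\wedge^dF_x$. Define
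$$P_x(u)=\frac{d^3}{ds^3}\Big|_{s=0}\big\langle\nu(e^{sN_u}F_x),\,e^{sN_u}\omega\big\rangle. \tag{3.1}$$
This is a homogeneous cubic polynomial in $N_u$, hence a sextic form in $u$, with coefficients in $\kappa$.

Two choices of $\nu$ differ by a constant, and $e^{sN_u}\omega$ has degree at most one in $s$. So $P_x$ does not depend on $\nu$. Changing $\omega$ multiplies it by a nonzero scalar. Its formation commutes with extension of $\kappa$.

**Proposition 3.1.** *Let $A$ be a complex abelian variety of dimension $d$. There are finitely many points $x_i\in S(\mathbb C)$ and isogenies $\alpha_i:\mathcal J_{x_i}\to A$ with the following property. For every $u\in H^1_{\rm dR}(A)$ outside $F^1$, some $P_{x_i}(\alpha_i^*u)$ is nonzero.*

*Proof.* The variety $A$ is isogenous to a principally polarized one. The group $\mathrm{Sp}_{2d}(\mathbb Q)$ is dense in $\mathrm{Sp}_{2d}(\mathbb R)$, and $S(\mathbb C)$ has open image in $\mathcal A_d(\mathbb C)$. So we may assume $A=\mathcal J_x$.

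Write $H=H^1(A,\mathbb C)$, $F=F_x$, $G=\mathrm{Sp}(H)$ and $\mathfrak g=\mathrm{Lie}\,G$. Let $Q\subset G$ be the stabilizer of $F$, with Lie algebra $\mathfrak q$. Use the period map to identify a small ball $\Omega$ about $x$ with a neighbourhood of $F$ in $G/Q$. Choose a holomorphic solution $\nu$ of (2.2) on $\Omega$. On the connected open set $\widetilde\Omega=\{\gamma\in G:\gamma F\in\Omega\}$, put
$$\Psi(\gamma)=\langle\nu(\gamma F),\gamma\omega\rangle.$$
Let $\mathfrak g$ act on functions by left-invariant vector fields.

Suppose that $\gamma\in\widetilde\Omega$ preserves $H^1(A,\mathbb Q)$, and let $x_\gamma\in\Omega$ have period $\gamma F$. Then $\gamma$ is an isomorphism of rational Hodge structures $H^1(A)\to H^1(\mathcal J_{x_\gamma})$. So an integer multiple of $\gamma$ is induced by an isogeny $\mathcal J_{x_\gamma}\to A$. Since $e^{sN_{\gamma u}}\gamma=\gamma e^{sN_u}$, we have
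$$P_{x_\gamma}(\gamma u)=(N_u^3\Psi)(\gamma), \tag{3.2}$$
using the generator $\gamma\omega$ at $x_\gamma$. By the Hilbert basis theorem, it suffices to show that the sextics (3.2), for all such rational $\gamma$, have no common zero $u\notin F$.

Suppose that $u$ is such a zero. By density, $N_u^3\Psi$ vanishes on the real points of $\widetilde\Omega$. Since it is holomorphic,
$$N_u^3\Psi=0\quad\text{on }\widetilde\Omega. \tag{3.3}$$

Choose a symplectic basis $a_1,\dots,a_d,b_1,\dots,b_d$ of $H$ such that the $a_j$ span $F$ and $b_d=u$. Let $\epsilon_j$ be the weight of $a_j$ for the diagonal torus. Take as simple roots $\epsilon_j-\epsilon_{j+1}$ for $j<d$, together with $2\epsilon_d$.

The algebra $\mathfrak q$ acts on $\Psi$ by the same character as on $\omega$. So $\Psi$ has weight $\epsilon_1+\dots+\epsilon_d$. It is killed by all positive root vectors and by the root vectors for $\epsilon_{j+1}-\epsilon_j$. The remaining negative simple root vector is $N_u$, which acts nilpotently on $\Psi$ by (3.3).

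A highest weight module whose generator is killed by a power of each negative simple root vector is finite-dimensional, hence irreducible [Hu, §21]. So there is a $\mathfrak g$-map $\mathcal V_x\to U(\mathfrak g)\Psi$ with $\omega\mapsto\Psi$; it is zero if $\Psi=0$. Composing with evaluation at $1\in G$, we find $c\in\mathcal V_x$ such that
$$(X\Psi)(1)=\langle c,X\omega\rangle\quad\text{for all }X\in U(\mathfrak g).$$
Thus $\Psi(\gamma)$ and $\langle c,\gamma\omega\rangle$ have the same Taylor series at $1$, and are equal.

It follows that $\nu-c$ is orthogonal to $F^d\mathcal V$ on $\Omega$. Differentiating, and using (2.3) and (K1), we see that it is orthogonal to $F^{d-1}\mathcal V$. Hence $\nu-c$ is a solution of (2.2) with values in $F^2\mathcal V$. This contradicts Lemma 2.1. ∎

The finiteness in Proposition 3.1 will allow us to choose the prime $p$ after the isogenies, although the relevant vector $u$ depends on $p$.

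## 4. The transcendental part of the $p$-adic regulator

Let $L/\mathbb Q_p$ be finite, with maximal unramified subfield $L_0$ and residue field of order $q$. Say that a crystalline representation $T$ of $G_L$ has weight $w$ if the eigenvalues of $\varphi^{[L_0:\mathbb Q_p]}$ on $D_{\rm cris}(T)$ are Weil numbers of absolute value $q^{w/2}$.

**Fact 2** ([BK, §3]; see also [Ne]). *If $T$ is crystalline of weight $w<0$, the functorial map*
$$\exp:D_{\rm dR}(T)/\mathrm{Fil}^0\to H^1_f(L,T)$$
*is bijective. For a crystalline extension $T'$ of $\mathbb Q_p$ by $T$, its inverse is given, up to a universal sign, by*
$$\log[T']=e_F-e_\varphi,$$
*where $e_F\in\mathrm{Fil}^0D_{\rm dR}(T')$ and $e_\varphi\in D_{\rm cris}(T')^{\varphi=1}$ lift $1$. If $w=-1$, every de Rham extension of $\mathbb Q_p$ by $T$ is crystalline.*

Let $X$ be an abelian variety of dimension $d$ over $\overline{\mathbb Q}_p$ with good reduction. We define a subspace $\mathsf G_f(X)\subset\mathsf G(X)$ and a $\mathbb Q$-linear map
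$$\Phi:\mathsf G_f(X)\to H^d_{\rm dR}(X)/F^1=H^d(X,\mathcal O_X).$$
The target is a line over $\overline{\mathbb Q}_p$. Below, $L$ is a sufficiently large field of definition. The constructions are compatible with enlarging $L$.

*The case $d=3$.* Put $T=H^3(X,\mathbb Q_p(2))$, which has weight $-1$. The Abel–Jacobi class $r(Z)\in H^1(L,T)$ of a homologically trivial cycle is represented by a subrepresentation of $H^3(X\setminus|Z|,\mathbb Q_p(2))$. It is de Rham, hence crystalline; see also [Ne]. Let $\Phi(Z)$ be the class of $\log r(Z)\in H^3_{\rm dR}/F^2$ modulo $F^1$.

Suppose that $Z$ is algebraically trivial. Then $Z=\Gamma_*\delta$ for a correspondence $\Gamma$ and a homologically trivial divisor $\delta$ on a smooth projective curve $C'$. The Kummer class of $\delta$ lies in the image of $\exp$ for $H^1(C',\mathbb Q_p(1))$, whatever the reduction of $C'$ [BK, 3.10.1 and 3.11]. The de Rham module of this representation equals its $\mathrm{Fil}^{-1}$. By functoriality, $\log r(Z)$ comes from
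$$\mathrm{Fil}^{-1}D_{\rm dR}(T)=F^1H^3_{\rm dR}.$$
So $\Phi(Z)=0$. Thus $\Phi$ is defined on $\mathsf G_f(X):=\mathsf G(X)$.

*The case $d=2$.* Put $T=H^2(X,\mathbb Q_p(2))/(\mathrm{NS}(X)\otimes\mathbb Q_p(1))$, which has weight $-2$. Since $H^3(X,\mathbb Q_p(2))^{G_L}=0$ by weights, the étale regulator gives a class $r(Z)\in H^1(L,T)$. It vanishes for decomposable $Z$ when $L$ is large. Let $\mathsf G_f(X)$ consist of the classes for which $r(Z)$ is crystalline for large $L$. Let $\Phi(Z)$ be $\log r(Z)$ modulo $F^1$. This makes sense because divisor classes lie in $F^1$.

In both cases $\Phi$ commutes with correspondences of degree zero, because the regulator, $\exp$ and the de Rham comparison isomorphism do.

Now fix $x\in S(\mathbb Z_p)$, and let $\mathbb D$ be its open residue polydisc. Condition (S2) allows us to use crystalline comparison in the following form.

**Fact 3** ([Fa, §§V–VI], [BO], [Sh]; compare [LV, §3]). *Let $\mathcal Y$ be $\mathcal J$ or $\mathcal U$. The bundle $H^i_{\rm dR}(\mathcal Y/S)$ has a basis of horizontal analytic sections on $\mathbb D$. Their $\mathbb Q_p$-span $D$ is the rational logarithmic crystalline cohomology of the special fibre, so it carries a Frobenius. For $y\in\mathbb D(L)$, the $p$-adic étale $H^i$ of $\mathcal Y_y$ is crystalline, with $D_{\rm cris}=D\otimes L_0$. The identification*
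$$D\otimes L=D_{\rm dR}=H^i_{\rm dR}(\mathcal Y_y/L)$$
*is evaluation at $y$, and the filtration is the Hodge filtration. These identifications respect pullback, cup products and Chern classes.*

**Proposition 4.1.** *There is an analytic solution $\nu_p$ of (2.2) on all of $\mathbb D$, defined over $\mathbb Q_p$, with the following property. For every $y\in\mathbb D(\overline{\mathbb Q}_p)$, the class $Z_y$ lies in $\mathsf G_f(\mathcal J_y)$, and*
$$\Phi(Z_y)=c_y\,\nu_p(y)\bmod F^1\qquad\text{for some }c_y\in\mathbb Q_p^\times.$$

*Proof.* Apply Fact 3 to (2.1), twisted by $2$. We obtain an exact sequence of spaces of horizontal sections
$$0\to D_V\to D_E\to\mathbb Q_p\to0.$$
Frobenius acts trivially on the quotient, and $D_V$ has weight $d-4<0$. So $1$ has a unique Frobenius-fixed lift $e_\varphi\in D_E$. Put $\nu_p=e-e_\varphi$.

For $y\in\mathbb D(L)$, the representation $E_y(2)$ is crystalline, with Frobenius module $D_E\otimes L_0$. The generator of its quotient defined by $Z_y$ is Frobenius-fixed, so it is a $\mathbb Q_p^\times$-multiple of $1$. By Fact 2, the logarithm of the extension is a $\mathbb Q_p^\times$-multiple of $e(y)-e_\varphi(y)$.

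If $d=3$, this extension is the image of $r(Z_y)$ under $T\to V_y(2)$. If $d=2$, it maps to $r(Z_y)$ under $V_y(2)\to T$. In both cases the map induces the identity of $H^d_{\rm dR}/F^1$. The claim follows from the functoriality of $\log$. ∎

## 5. A lemma on $p$-adic analytic functions

Write $\Theta=z\,d/dz$.

**Lemma 5.1.** *Let $K'\subset\mathbb C_p$ be a complete discretely valued extension of $\mathbb Q_p$. Let $f\in K'[[z-1]]$ converge on $|z-1|<1$, and suppose that $g=\Theta^2f$ has bounded coefficients. If $f(\zeta)\in K'$ for every $\zeta\in\mu_{p^\infty}$, then $g$ is constant.*

*Proof.* We use Amice's theorem [Cz, §II]. The transform $\mu\mapsto\int_{\mathbb Z_p}z^t\,d\mu(t)$ identifies locally analytic distributions on $\mathbb Z_p$ with series converging on the open disc. Bounded measures correspond to bounded series, and multiplication by $t$ corresponds to $\Theta$.

Let $\mu_f$ and $\mu_g=t^2\mu_f$ correspond to $f$ and $g$. Then $\mu_g$ is a bounded measure. For each $j\geq0$, the restriction of $\mu_f$ to $p^j\mathbb Z_p^\times$ is the measure $t^{-2}\mu_g$, of norm at most $p^{2j}\|\mu_g\|$.

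Since $K'$ is discretely valued, the image of its cyclotomic character contains $1+p^m\mathbb Z_p$ for some $m\ge1$. For $a$ in this group, the hypothesis gives $f(\zeta^a)=f(\zeta)$. Fourier inversion gives
$$\mu_f(b+p^n\mathbb Z_p)=p^{-n}\sum_{\zeta^{p^n}=1}\zeta^{-b}f(\zeta).$$
Hence $\mu_f(ab+p^n\mathbb Z_p)=\mu_f(b+p^n\mathbb Z_p)$.

Take $b\in p^j\mathbb Z_p^\times$ and $n\ge j+m$. The ball $b+p^n\mathbb Z_p$ is the disjoint union of $p^r$ balls of the form $ab+p^{n+r}\mathbb Z_p$, with $a\in1+p^m\mathbb Z_p$. Therefore
$$|\mu_f(b+p^n\mathbb Z_p)|=|p^r\mu_f(b+p^{n+r}\mathbb Z_p)|\le p^{2j-r}\|\mu_g\|.$$
Letting $r\to\infty$, we see that the measure $t^{-2}\mu_g$ vanishes on all small balls in $p^j\mathbb Z_p^\times$. So it is zero there, and so is $\mu_g$.

A locally constant function vanishing at $0$ is supported on finitely many of the sets $p^j\mathbb Z_p^\times$, so $\mu_g$ kills it. By continuity, $\mu_g$ is a multiple of the Dirac measure at $0$. Thus $g$ is constant. ∎

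## 6. The Picard–Fuchs equation on a Serre–Tate disc

Let $p$ be odd. Put $W=W(\overline{\mathbb F}_p)$, $K=W[1/p]\subset\mathbb C_p$ and $R=W[[z-1]]$. Extend the Frobenius $\sigma$ of $W$ to $R$ by $\sigma(z)=z^p$.

Let $x\in S(\mathbb Z_p)$ and $B=\mathcal J_x$. In this section $H=H^1_{\rm dR}(B_W/W)$, with Hodge submodule $F$ and crystalline Frobenius $\varphi$. We have
$$\varphi(F)\subset pH,\qquad\langle\varphi v,\varphi v'\rangle=p\,\sigma\langle v,v'\rangle.$$

Suppose that $u\in H$ satisfies $\varphi u=u$, and put $N=N_u$. Then
$$N\varphi v=\langle\varphi v,\varphi u\rangle u=p\,\varphi Nv. \tag{6.1}$$

We use two standard results.

**Fact 4** ([dJ, Main Theorem 1 and §2], [Me]). *Dieudonné theory gives an anti-equivalence between $p$-divisible groups over $R/p$ and finite free $R$-modules $M$ equipped with a topologically quasi-nilpotent connection and a horizontal map $\varphi:\sigma^*M\to M$ whose cokernel is killed by $p$. The Hodge filtration is the direct summand of $M/p$ whose Frobenius pullback is $\ker(\varphi\bmod p)$. Lifts of the group to $R$ correspond to lifts of this summand to $M$. These constructions respect duality and base change.*

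**Fact 5** ([BO, §2 and Theorem 3.15]). *Let two abelian schemes over the ring of integers of a finite extension of $K$ have the same special fibre. Crystalline cohomology gives an isomorphism $\tau$ between the groups $H^1_{\rm dR}$ of their generic fibres. If $\tau$ preserves the Hodge filtration, some $p^n\tau$ is induced by an isogeny. For two fibres of an abelian scheme over $R$, the map $\tau$ is parallel transport.*

**Lemma 6.1.** *There is a map $\xi:\operatorname{Spec}R\to S$ with $\xi(1)=x$ such that*
$$H^1_{\rm dR}(\xi^*\mathcal J/R)=H\otimes R,\qquad F^1=F\otimes R,\qquad\nabla=d+N\frac{dz}z,$$
*with the constant symplectic pairing. For each $\zeta\in\mu_{p^\infty}$ there is an isogeny $\psi_\zeta:B\to\mathcal J_{\xi(\zeta)}$ over $K(\zeta)$ which, in this frame, acts on $H^1_{\rm dR}$ as a power of $p$.*

*Proof.* Give $M=H\otimes R$ the stated connection and the Frobenius $\varphi\otimes\sigma$. Frobenius is horizontal by (6.1), since $\sigma^*(dz/z)=p\,dz/z$. The connection is topologically quasi-nilpotent, because $z^n\nabla_{d/dz}^n$ acts on $H$ as
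$$N(N-1)\cdots(N-n+1)=(-1)^{n-1}(n-1)!\,N.$$
The pairing is horizontal and compatible with Frobenius. The summand $F\otimes R$ is Lagrangian and lifts the Hodge filtration modulo $p$.

Fact 4 now gives a principally polarized $p$-divisible group over $R$ whose fibre at $z=1$ is $B_W[p^\infty]$. By the Serre–Tate theorem [Ka, §1], it comes from a formal deformation of the principally polarized abelian scheme $B_W$. Since $S$ is affine and étale over $\mathcal A_d$, this deformation is induced by a map $\xi$ with $\xi(1)=x$. Its de Rham cohomology, with the Gauss–Manin connection, is the Dieudonné module $M$ [MM].

Parallel transport from $1$ to $z$ is $1-N\log z$. At $z=\zeta$ this is the identity, so it preserves the Hodge filtration. Fact 5 gives $\psi_\zeta$. ∎

**Proposition 6.2.** *Let $p$ be odd, $x\in S(\mathbb Z_p)$ and $B=\mathcal J_x$. Suppose that $P_x(u)\ne0$ for some Frobenius-fixed $u\in H[1/p]$. Then $\Phi$ maps $\mathsf C(B_{\overline{\mathbb Q}_p})\cap\mathsf G_f(B_{\overline{\mathbb Q}_p})$ onto an infinite-dimensional $\mathbb Q$-vector space.*

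*Proof.* Multiplying $u$ by a power of $p$, we may assume $u\in H$. Take $\xi$ from Lemma 6.1. It maps the open disc $|z-1|<1$ into the residue polydisc of $x$.

Choose a generator $\omega$ of $F^d\mathcal V_x$ over $\mathbb Q_p$. Extend it to the section of $\xi^*F^d\mathcal V$ that is constant in the frame of Lemma 6.1. With $\nu_p$ as in Proposition 4.1, put
$$f(z)=\langle\xi^*\nu_p,\omega\rangle\in K[[z-1]].$$
This series converges on the open disc.

*Step 1: the inhomogeneous Picard–Fuchs equation.* We have $\nabla_\Theta\omega=N\omega$ and $\nabla_\Theta^2\omega=N^2\omega=0$. So the Picard–Fuchs operator is $\Theta^2$. By (2.2) and (2.3), $\Theta f=\langle\xi^*\nu_p,N\omega\rangle$. Differentiating again gives
$$\Theta^2f=g,\qquad g:=\langle(\xi^*\eta)(\Theta),N\omega\rangle.$$
The form $\eta$ is algebraic on $S_{\mathbb Q}$, the map $\xi$ is an $R$-point of $S$, and $\Theta$ preserves $R$. Hence $g\in R[1/p]$. In particular, $g$ has bounded coefficients.

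*Step 2: $g$ is not constant.* Substitute $z=e^s$ formally. The horizontal sections are $e^{-sN}v$ for constant $v$. In the horizontal trivialization, the Hodge subspace is therefore $e^{sN}F$, and our section $\omega$ is $e^{sN}\omega$. The Taylor series of $\nu_p$ at $x$ is a formal solution of (2.2). So (3.1) gives
$$(\Theta g)(1)=(\Theta^3f)(1)=P_x(u)\ne0.$$

*Step 3: the values at roots of unity.* Apply Lemma 2.2 to $\mathbb C_p/\overline{\mathbb Q}_p$. It shows that $\xi(\zeta)$ and $\psi_\zeta$ are defined over $\overline{\mathbb Q}_p$. By Proposition 4.1, the class $Z^\zeta=\psi_\zeta^*Z_{\xi(\zeta)}$ lies in $\mathsf C\cap\mathsf G_f$. By the same proposition and Lemma 6.1,
$$\langle\Phi(Z^\zeta),\omega\rangle\in\mathbb Q_p^\times\cdot f(\zeta).$$

Suppose that the elements $\Phi(Z^\zeta)$ span a finite-dimensional $\mathbb Q$-space. Their pairings with $\omega$ lie in $\overline{\mathbb Q}_p$, so they all lie in one finite extension $L$ of $\mathbb Q_p$. Then $f(\zeta)\in L$ for every $\zeta$. By Step 1 and Lemma 5.1, applied with $K'=LK$, the function $g$ is constant. This contradicts Step 2. ∎

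## 7. Proofs of the main results

We do not need a prime of ordinary reduction. One unit eigenvalue of Frobenius is enough.

**Lemma 7.1.** *Let $\Lambda$ be a finitely generated domain, smooth over $\mathbb Z$, and let $A$ be an abelian scheme of relative dimension $d\in\{2,3\}$ over $\Lambda$. There are an odd prime $p$ and an injection $\Lambda\to\mathbb Z_p$ such that $H^1_{\rm dR}(A_W/W)[1/p]$ contains a Frobenius-fixed vector outside $F^1$.*

*Proof.* A closed point of $\operatorname{Spec}\Lambda_{\mathbb Q}$ gives a map $\Lambda\to\mathcal O_{\kappa}[1/n]$ for some number field $\kappa$. Enlarge $\kappa$ so that $A_\kappa[5]$ is constant. Choose a prime of $\kappa$ with residue field $\mathbb F_p$, where $p\nmid5n$ and $p>4d^2$.

The trace $a$ of Frobenius on $H^1$ of the reduction satisfies
$$a\equiv2d\not\equiv0\pmod5,\qquad |a|\le2d\sqrt p<p.$$
So $p\nmid a$, and some Frobenius eigenvalue is a $p$-adic unit.

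Near the resulting point $\Lambda\to\mathbb F_p$, choose étale coordinates $t_1,\dots,t_r$ over $\mathbb Z$. Send them to elements of $\mathbb Z_p$ that have the prescribed residues and are algebraically independent over $\mathbb Q$. Hensel's lemma gives a lift $\Lambda\to\mathbb Z_p$. It is injective, since $\Lambda$ is a domain whose fraction field is algebraic over $\mathbb Q(t_1,\dots,t_r)$.

The crystalline $H^1$ of the reduction has a nonzero part of slope zero. By the Dieudonné–Manin classification, it has a nonzero Frobenius-fixed vector $u$ over $W[1/p]$. Scale $u$ by a power of $p$ so that it is primitive in $H^1_{\rm dR}(A_W/W)$. Frobenius is divisible by $p$ on $F^1$, so $u\notin F^1$. ∎

**Theorem 7.2.** *Let $k_0$ be an algebraic closure of a finitely generated field of characteristic zero. Let $A$ be an abelian variety of dimension $d\in\{2,3\}$ over $k_0$. There are a prime $p$ and an embedding $k_0\to\overline{\mathbb Q}_p$ such that $A_{\overline{\mathbb Q}_p}$ has good reduction and*
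$$\dim_{\mathbb Q}\Phi\big(\mathsf C(A_{\overline{\mathbb Q}_p})\cap\mathsf G_f(A_{\overline{\mathbb Q}_p})\big)=\infty.$$

*Proof.* Embed $k_0$ in $\mathbb C$, and take $x_i$ and $\alpha_i$ from Proposition 3.1. They are defined over $k_0$ by Lemma 2.2. So the sextics $u\mapsto P_{x_i}(\alpha_i^*u)$ on $H^1_{\rm dR}(A/k_0)$ are defined over $k_0$. Their common zero locus lies in $F^1$ over $\mathbb C$. By the Nullstellensatz, the same holds over every extension of $k_0$.

Choose a finitely generated subring $\Lambda\subset k_0$, smooth over $\mathbb Z$, such that:

- $k_0$ is algebraic over the fraction field of $\Lambda$;
- $A$ extends to an abelian scheme over $\Lambda$;
- each $x_i$ lies in $S(\Lambda)$, and each $\alpha_i$ extends to an isogeny over $\Lambda$.

This is possible because there are only finitely many $x_i$.

Take $p$, the injection $\Lambda\to\mathbb Z_p$ and the vector $u$ from Lemma 7.1. Extend the injection to $k_0\to\overline{\mathbb Q}_p\subset\mathbb C_p$. Since $u\notin F^1$, we have $P_{x_i}(\alpha_i^*u)\ne0$ for some $i$. The vector $\alpha_i^*u$ is Frobenius-fixed, and $x_i\in S(\mathbb Z_p)$. So Proposition 6.2 applies to $\mathcal J_{x_i}$.

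Finally, pull back along any isogeny $A\to\mathcal J_{x_i}$. This preserves $\mathsf C$ and $\mathsf G_f$, commutes with $\Phi$, and is bijective on $H^d(\mathcal O)$. ∎

**Proof of Theorems A and B.** The variety $A$ descends to an abelian variety $A_0$ over a subfield $k_0\subset k$ as in Theorem 7.2. By Lemma 2.2,
$$\mathsf C(A)\cong\mathsf C(A_0)\cong\mathsf C\big((A_0)_{\overline{\mathbb Q}_p}\big).$$
The last space is infinite-dimensional by Theorem 7.2. ∎

**Proof of Corollary C.** For (1), let $\pi:Y\to A$ be the surjection, $h$ an ample class and $n=\dim Y$. The map $Z\mapsto h^{i-2}\pi^*Z$ is injective on rational Griffiths groups. Indeed, composing it with $\pi_*(h^{n-1-i}\,\cdot\,)$ gives multiplication by a positive integer.

Next let $Y$ have dimension $d$ and $H^d(Y,\mathcal O)\ne0$, and suppose there is a dominant rational map $A\dashrightarrow Y$ from an abelian variety of dimension $d$. We may assume that these data are defined over $k_0$. Let $\Gamma$ be the closure of the graph. Pullback $H^d(Y,\mathcal O)\to H^d(A,\mathcal O)$ is injective, hence bijective. So $\Gamma^*\Gamma_*$ acts on $H^d(A,\mathcal O)$ by the degree $m>0$ of the map. Therefore
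$$\Phi(\Gamma^*\Gamma_*Z)=m\,\Phi(Z).$$
By Theorem 7.2 and Lemma 2.2, $\Gamma_*\mathsf C(A)\subset\mathsf G(Y)$ is infinite-dimensional. This proves (2) and the Kummer case of (3).

A complex K3 surface of Picard rank at least $19$ has a dominant rational map of degree two to a Kummer surface [Mo]. The group $CH^2(-,1)_{\rm ind}\otimes\mathbb Q$ is a birational invariant of smooth projective surfaces, and pullback by a generically finite surjection is injective on it. This completes (3). ∎

**Remark.** The hypothesis on the characteristic is needed in Theorem A. Over $\overline{\mathbb F}_p$, the Griffiths group of an abelian threefold is torsion [So].
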